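\documentclass[11pt,reqno]{amsart}
\usepackage[left=3cm,right=3cm,bottom=3.5cm]{geometry}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\ti}{\mathsf{t}}
\newcommand{\tr}{\mathsf{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\diag}{diag}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{The restriction conjecture for the hyperbolic hyperboloid}
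\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine all pairs $(p,q)$ for which the Fourier extension operator of the one-sheeted hyperboloid in $\R^3$, with its Lorentz-invariant measure, maps $L^p$ to $L^q$. The optimal inequalities of Bruce, Oliveira e Silva, and Stovall for $q>\frac{10}3$ are thereby extended to $q>3$, including the parabolic scaling line and the diagonal. The proof uses the geometric propagation theorem from a recent preprint of OpenAI, bilinear refined decoupling, and the wave envelope estimate for the cone.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We study the Fourier extension operator of the hyperbolic hyperboloid
\[
\Gamma:=\{(\tau,\xi)\in\R^{1+2}:|\xi|^2-\tau^2=1\}.
\]
This surface carries a Lorentz-invariant measure, given on each of the halves $\pm\tau>0$ by $\dd\sigma=(|\xi|^2-1)^{-1/2}\dd\xi$, and we set $\cE f(z):=\int_\Gamma e^{2\pi iz\cdot\zeta}f(\zeta)\,\dd\sigma(\zeta)$. As in \cite{BOS}, $\cR^*(p\to q)$ stands for the inequality $\|\cE f\|_{L^q(\R^3)}\lesssim\|f\|_{L^p(\Gamma;\dd\sigma)}$, and $\cR_0^*(p\to q)$ for the same inequality restricted to functions supported in $\{|\xi|\lesssim1\}$.

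The problem combines two difficulties: $\Gamma$ is a saddle at every point, and it degenerates to a cone at infinity. Building on work of Lee \cite{Lee}, Vargas \cite{Vargas}, and Stovall \cite{Stovall}, Bruce, Oliveira e Silva, and Stovall \cite{BOS} found the exact range of $\cR^*(p\to q)$ for $q>\frac{10}3$. More is known at low frequencies. Bruce \cite{Bruce} reached $q>\frac{13}4$. After the work of Wang--Wu \cite{WW} and Demeter--Wu \cite{DW}, Guo, Liu, and Xi \cite{GLX} reached $q>\frac{22}7$, $q>2p'$, for compact negatively curved surfaces; see Craig--Stovall \cite{CS} for the line $q=2p'$. However, the passage from local to global bounds in \cite{BOS} loses in the exponent. From $\frac{22}7$ it produces $q>\frac{16}5$ on the line $q=2p'$ and $q>\frac{42}{13}$ on the diagonal. Even the full local conjecture would produce only $q>\frac{28}9$ and $q>\frac{22}7$, respectively.

Recently, OpenAI \cite{OAI1,OAI2} obtained the range $q>3$ for compact positively curved surfaces, and Temur \cite{Temur} used the geometric theorem of \cite{OAI1} to treat the hyperbolic paraboloid. Our main result settles the global problem for $\Gamma$.

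\begin{theorem}\label{T:main}
Let $1\le p,q\le\infty$. Then $\cR^*(p\to q)$ holds if and only if
\[
2p'\le q\le3p',\qquad q\ge p,\qquad (p,q)\notin\{(3,3),(4,4)\}.
\]
\end{theorem}

Necessity is \cite[Proposition~1.2]{BOS}, and sufficiency for $q>\frac{10}3$ is \cite[Theorem~1.1]{BOS}. To our knowledge, the range $3<q\le\frac{22}7$ is new even at low frequencies. Most of our work goes into the following critical estimate, whose loss is arbitrarily small in the frequency scale as well as in the spatial scale.

\begin{theorem}\label{T:cubic}
Let $\eps>0$ and $R\ge2$. If $f$ is supported in $\Gamma\cap B(0,R)$ and $B_R\subset\R^3$ is any ball of radius $R$, then
\[
\|\cE f\|_{L^3(B_R)}\lesssim_\eps R^\eps\|f\|_{L^3(\Gamma;\dd\sigma)}.
\]
\end{theorem}

The proof quotes three deep results: the bilinear refined decoupling theorem of Demeter--Wu (Theorem~\ref{T:DW} below), the geometric propagation theorem of OpenAI (Theorem~\ref{T:OAI}), and the wave envelope estimate of Guth--Wang--Zhang (Theorem~\ref{T:GWZ}). The first two are taken from preprints, and we do not reprove them.

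Several ideas are also borrowed. Measuring concentration by ellipses, balancing second against fourth moments, and passing to ranges of scales on which the set of times is regular all come from \cite{OAI1}. The use in that scheme of rectangles of varying eccentricity and of bilinear refined decoupling is due to Temur \cite{Temur}. Refined decoupling was recast as a weighted $L^2$ inequality by Carbery, Iliopoulou, and Wang \cite{CIW}.

Two points are specific to $\Gamma$. First, the cross sections of the wave packets rotate with the frequency. An identity for the rulings shows that packets which pass through a common tube have the same cross section, up to the section of that tube (Lemma~\ref{L:geom}(2)). This allows us to propagate all the unit sectors of a dyadic annulus together, instead of decoupling them as in \cite{BOS}. Second, we stop the propagation at the scale where $\Gamma$ becomes indistinguishable from the cone. The resulting information (Proposition~\ref{P:mass}) is just what the wave envelope estimate needs as input.

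\subsection*{Overview}
Section~\ref{S:geom} introduces coordinates along the rulings and states Proposition~\ref{P:mass}. Its proof has an analytic part, in Section~\ref{S:step}, and a geometric part, in Section~\ref{S:prop}. Theorem~\ref{T:cubic} is deduced in Section~\ref{S:cone}, and the spatial loss is removed in Section~\ref{S:eps}. In Section~\ref{S:low} we reach the line $q=2p'$ at low frequencies. Section~\ref{S:global} completes the proof of Theorem~\ref{T:main}.

\subsection*{Notation}
Implicit constants may depend on Lebesgue exponents and on the small parameters $\eps,\delta,\kappa$, but never on the scales or on $f$. In an exponent of the form $C\kappa$, the constant $C$ is absolute. If $T$ is a centrally symmetric set, $CT$ is its dilate about its center. Points of physical space are written $z=(x,t)\in\R^2\times\R$.

\section{Tiles, planks, and tubes}\label{S:geom}

In the linear coordinates $\eta=(\tau+\xi_1,\xi_2,\tau-\xi_1)$ we have $\Gamma=\{\eta_2^2-\eta_1\eta_3=1\}$, and $\dd\sigma$ is a multiple of $|\eta_1|^{-1}\dd\eta_1\dd\eta_2$. We parametrize the half $\eta_1>0$ by $\eta=2\Sigma(a,b)$, where
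\[
\Sigma(a,b):=\frac1{a-b}\Big(1,\frac{a+b}2,ab\Big),\qquad a>b.
\]
The coordinate curves are the rulings, and $\dd\sigma$ is a multiple of $(a-b)^{-2}\dd a\,\dd b$. The maps $(a,b)\mapsto(\gamma a+c,\gamma b+c)$, $\gamma>0$, are induced by Lorentz transformations. For $\gamma=1$ the transformation is
\[
N_cy:=(y_1,\ y_2+cy_1,\ y_3+2cy_2+c^2y_1).
\]

Until the end of Section~\ref{S:cone} we fix $0<\kappa<\frac1{10}$ and integers $\ell,n$ with $3\le\ell\le\kappa n$. They depend only on $\kappa$ and will be chosen in Section~\ref{S:prop}. Let $K$ be a large power of $4$, and set
\[
R:=K^n,\qquad\beta:=K^{-\ell}\ge R^{-\kappa},\qquad r_j:=\beta^{-2}K^j\quad(0\le j\le n).
\]
The notation $o(1)$ refers to $K\to\infty$. We work on
\[
\Omega:=\bigcup_{k\in\Z,\,|k|\le R}\theta^k,\qquad\theta^k:=[2k+1,2k+1+\beta)\times[2k,2k+\beta),
\]
where $a-b=1+O(\beta)$. For bounded $f$ and $\theta\subseteq\Omega$, let $F_\theta(z):=\int_\theta e^{2\pi iz\cdot\Sigma(a,b)}f(a,b)\,\dd a\,\dd b$.

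A \emph{$j$-tile} is a dyadic rectangle $\theta=I\times J\subseteq\Omega$ of area $r_j^{-1}$. Let $(a_0,b_0)$ be its lower left corner. We give the point $(a,b)=(a_0+|I|u_1,b_0+|J|u_2)$ the \emph{normalized coordinates} $u\in[0,1)^2$. Put
\[
v(c):=(-c,1),\qquad U(a,b):=(ab,-a-b),\qquad U_\theta:=U(a_0,b_0),
\]
and let $A_\theta$ be the matrix with columns $|I|^{-1}(v(a_0),0)$, $|J|^{-1}(v(b_0),0)$, $r_j(U_\theta,1)$. A direct computation gives, for a constant vector $c_\theta$,
\begin{equation}\label{E:normal}
A_\theta^\tr\Sigma(a,b)=c_\theta+\frac{\HH(u)}{a-b},\qquad\HH(u):=(u_1,u_2,u_1u_2).
\end{equation}
We also use the parallelogram
\[
\Pi_\theta:=\big\{y_1|I|^{-1}v(a_0)+y_2|J|^{-1}v(b_0):|y_1|,|y_2|\le\tfrac12\big\},\qquad|\Pi_\theta|\sim r_j.
\]

\begin{lemma}\label{L:geom}
\begin{enumerate}
\item Let $\theta'\subseteq\theta$ be tiles. Suppose that, in the normalized coordinates of $\theta$, the tile $\theta'$ has corner $u$ and sides $L_1^{-1},L_2^{-1}$. Then
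\begin{equation}\label{E:nest}
A_\theta^{-1}A_{\theta'}=\left(\begin{pmatrix}1&0&-u_2\\0&1&-u_1\\0&0&1\end{pmatrix}+O(\beta)\right)\diag(L_1,L_2,L_1L_2).
\end{equation}
Moreover, $\|A_{\theta'}^{-1}A_\theta\|\lesssim1$, $\Pi_{\theta'}\subseteq CL_1L_2\Pi_\theta$, and $U(\theta)\subseteq U_\theta+C|\theta|\Pi_\theta$.
\item Let $\theta,\tilde\theta$ be $j$-tiles with the same dimensions. If an origin-symmetric convex set $E$ contains $\beta r_j(U_\theta-U_{\tilde\theta})$, then $\Pi_{\tilde\theta}\subseteq C(\Pi_\theta+E)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $v(c)-v(c')=\frac{c-c'}{a_0-b_0}(v(a_0)-v(b_0))$ and
\[
U(a,b)-U_\theta=-(a-a_0)v(b_0)-(b-b_0)v(a).
\]
Hence, for $(a,b)\in\theta$, the matrix $A_\theta^{-1}$ sends $(v(a),0)$, $(v(b),0)$, and $(U(a,b),1)$ to
\[
|I|(e_1+O(\beta)),\qquad|J|(e_2+O(\beta)),\qquad|\theta|(e_3-u_2e_1-u_1e_2+O(\beta)),
\]
where the errors have no third component. This implies all of (1).

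For (2), let $(a,b)$ and $(\tilde a,\tilde b)$ be the corners, and put $\lambda:=a+b-\tilde a-\tilde b$. Then
\begin{align*}
(b-\tilde a)\big(v(b)-v(\tilde b)\big)&=U_\theta-U_{\tilde\theta}+\lambda v(b),\\
(a-\tilde b)\big(v(a)-v(\tilde a)\big)&=U_\theta-U_{\tilde\theta}+\lambda v(a).
\end{align*}
By the definition of $\Omega$, both $|b-\tilde a|$ and $|a-\tilde b|$ are $\gtrsim1+|\lambda|$. Since $|I|^{-1},|J|^{-1}\le\beta r_j$, the vectors $|I|^{-1}v(\tilde a)$ and $|J|^{-1}v(\tilde b)$ lie in $C(\Pi_\theta+E)$.
\end{proof}

\begin{definition}
A \emph{$j$-interval} is a dyadic interval of length $r_j$. A \emph{$j$-tube} is a set
\[
P=\{(x,t):t\in\ti,\ x\in x_P(t)+E\},
\]
where $\ti$ is a $j$-interval, the \emph{axis} $x_P:\R\to\R^2$ is affine, and the \emph{section} $E$ is an origin-symmetric convex body. A \emph{$j$-plank} is a set $T=A_\theta(h+[0,1)^3)$, $h\in\Z^3$, labeled by the $j$-tile $\theta=\theta(T)$. A family of planks is \emph{homogeneous} if its tiles all have the same dimensions.
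\end{definition}

Up to its boundary, a $j$-plank $T$ is a $j$-tube with section $\Pi_\theta$ and velocity $x_T'=U_\theta$. We denote its time interval by $\ti(T)$. If $T$ lies in a $j$-tube $P$ with section $E$, then
\begin{equation}\label{E:contain}
\Pi_\theta\subseteq E,\qquad U_\theta-x_P'\in2r_j^{-1}E.
\end{equation}
The \emph{mass} of $T$ is
\[
\mm(T):=\int|F_\theta|^2w_T,\qquad w_T(z):=(1+|A_\theta^{-1}z-h|)^{-4(n-j+1)},
\]
and $\mm(\cX):=\sum_{T\in\cX}\mm(T)$. By \eqref{E:normal}, $F_\theta\circ A_\theta$ has spectrum of bounded diameter, so
\begin{equation}\label{E:lc}
|F_\theta(z)|^2w_T(z)\lesssim|T|^{-1}\mm(T)\qquad(z\in\R^3).
\end{equation}
By Plancherel's theorem in $x$, every $j$-tile $\theta$ and $j$-interval $\ti$ satisfy
\begin{equation}\label{E:planch}
\sum_{\theta(T)=\theta,\ \ti(T)=\ti}\mm(T)\lesssim r_j\|f\|_{L^2(\theta)}^2.
\end{equation}

The next two sections prove the following inequality between mass and volume.

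\begin{proposition}\label{P:mass}
Let $K$ be sufficiently large. Let $\cX$ be a family of $0$-planks contained in $\{|x|\le R^{10},|t|\le r_n\}$. Suppose that each of them lies in a member of a finite family $\mathcal P$ of $0$-tubes. Then
\[
\mm(\cX)^3\le R^{C\kappa}\|f\|_\infty^2\|f\|_2^4\sum_{P\in\mathcal P}|P|.
\]
\end{proposition}

\section{A weighted inequality between consecutive scales}\label{S:step}

Call a $j$-plank $T$ a \emph{child} of a $(j+1)$-plank $T'$ if $\theta(T)\supseteq\theta(T')$, $\ti(T)\subseteq\ti(T')$, and $T\subseteq10T'$. For dyadic $\nu,\rho\in[K^{-1},1]$, we say that $T'$ is \emph{$(\nu,\rho)$-rich} for a family $\cX$ of $j$-planks if there are $\nu K$ distinct $j$-intervals, each of which is the time interval of at least $\rho K$ children of $T'$ in $\cX$.

\begin{proposition}\label{P:step}
Let $j<n$, and let $\cX$ be a finite homogeneous family of $j$-planks. There exist $\nu,\rho$ and a finite homogeneous family $\cX'$ of $(j+1)$-planks, all $(\nu,\rho)$-rich for $\cX$, such that
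\[
\mm(\cX)\le K^{o(1)}\min\{\nu,\sqrt{\nu\rho}\}\,\mm(\cX').
\]
The $o(1)$ is uniform in $f$ and $\cX$.
\end{proposition}

We first state the decoupling theorem. For a dyadic rectangle $\omega\subseteq[0,1)^2$ with corner $u$ and sides $L_1^{-1},L_2^{-1}$, let $D_\omega$ be the matrix in \eqref{E:nest} without the error term. Fix a Schwartz function $\psi$ such that $\widehat\psi\ge0$ equals $1$ on $[-\frac14,\frac14]^3$ and is supported in $[-\frac12,\frac12]^3$. For $w=(\omega,h)$ with $h\in\Z^3$, put
\[
\varphi_w(z):=e^{2\pi iz\cdot\HH(u)}\psi(8D_\omega^{-1}z-h),\qquad Z_w(\Lambda):=\{z:|D_\omega^{-1}z-h/8|_\infty\le\Lambda\}.
\]
The \emph{$H$-grid} of a rectangle is its partition into $H\times H$ congruent cells. Two cells are \emph{separated} if their projections to each axis are a positive distance apart.

\begin{theorem}[{\cite[Theorem~1.10]{DW}}]\label{T:DW}
Let $\delta>0$, let $H\le L$ be powers of $2$, and let $\varpi_1,\varpi_2$ be separated cells of the $H$-grid of a dyadic rectangle $\varpi$. For $i=1,2$, let $S_i=\sum_{w\in\cW_i}c_w\varphi_w$, where $\cW_i$ is a finite set of pairs $(\omega,h)$ with $\omega\subseteq\varpi_i$ in the $L$-grid of $\varpi$. Let $Y$ be a union of disjoint translates of $D_\varpi B(0,L)$ inside one translate of $D_\varpi B(0,L^2)$. Suppose that each of them meets at most $M_i\ge1$ of the sets $Z_w(L^\delta)$, $w\in\cW_i$. Then
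\[
\int_Y|S_1S_2|^2\lesssim_{\delta,H}L^\delta\prod_{i=1}^2\Big(M_i\sum_{w\in\cW_i}\|c_w\varphi_w\|_4^4\Big)^{1/2}.
\]
\end{theorem}

For $\varpi=[0,1)^2$ this is the formulation in \cite[Section~2.2]{Temur}. The general case follows from the substitution $z\mapsto D_\varpi z$.

\begin{proof}[Proof of Proposition~\ref{P:step}]
\emph{Step 1: Reductions.} Let $\gamma(T')$ be the largest value of $\min\{\nu,\sqrt{\nu\rho}\}$ among the pairs for which $T'$ is $(\nu,\rho)$-rich, and $0$ if there are none. Fix a $j$-tile $\theta$, and let $X$ be the union of its planks in $\cX$. We will show that, for every small $\delta>0$,
\begin{equation}\label{E:weighted}
\int_X|F_\theta|^2\lesssim K^{O(\delta)}\sum_{\theta(T')\subseteq\theta}\gamma(T')\mm(T').
\end{equation}
To see that this suffices, modulate $f$ so as to translate its extension by $A_\theta y$. By Lemma~\ref{L:geom}(1), this multiplies $\mm(T')$ by $O((1+|y|)^{4(n-j)})$. Integrating against $(1+|y|)^{-4(n-j+1)}\dd y$, we may therefore replace the left side of \eqref{E:weighted} by the total mass of the planks making up $X$. We then sum over the disjoint tiles $\theta$ of $\cX$, and pigeonhole the $O(\log^3K)$ possibilities for $\nu$, $\rho$, and the dimensions of $\theta(T')$.

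Make the substitution $z\mapsto A_\theta z$ and use normalized coordinates on $\theta$, keeping the same notation. Now $X$ is a union of unit lattice cubes, and the $(j+1)$-tiles are the dyadic rectangles $\omega\subseteq[0,1)^2$ of area $K^{-1}$. Their planks are translates of $D_\omega(\mathrm{Id}+O(K^{-2}))[0,1)^3$, of volume $\sim K^2$. After removal of a common modulation, $F_\omega$ has spectrum within $O(K^{-3})$ of $\HH(\omega)$. By Poisson summation,
\begin{equation}\label{E:sample}
F_\omega=\sum_{h\in\Z^3}c_{\omega,h}\varphi_{\omega,h},\qquad|c_{\omega,h}|=|F_\omega(D_\omega h/8)|.
\end{equation}

\emph{Step 2: Broad--narrow decomposition.} We argue as in \cite{DW,Temur}. Let $H$ be a power of $4$ with $H^\delta\ge15$. Given $z$ and a rectangle $\varpi$, choose a cell of its $H$-grid whose contribution to $F_\varpi(z)$ is largest in modulus. The cells not separated from this one fill at most three rows and three columns. By inclusion--exclusion,
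\[
|F_\varpi|\le15\max_{\varpi'}|F_{\varpi'}|+H^2\max_{\varpi_1,\varpi_2}\min_i|F_{\varpi_i}|,
\]
where $\varpi'$ runs over rows, columns, and cells, and $\varpi_1,\varpi_2$ over separated cells. Start with $[0,1)^2$ and iterate as long as $K|\varpi|\ge H^2$. There are at most $\log_HK$ steps, so
\begin{equation}\label{E:bn}
|F_\theta|^2\lesssim K^{2\delta}\Big(\sum_{|\omega|=1/K}|F_\omega|^2+\sum_\varpi\sum_{\varpi_1,\varpi_2}\min_i|F_{\varpi_i}|^2\Big),
\end{equation}
where now $K|\varpi|=L^2$ for some dyadic $L\ge H$.

Sort the unit time intervals according to how many cubes of $X$ meet $T'$ in them. As $\nu\rho\le\min\{\nu,\sqrt{\nu\rho}\}$, we get $|X\cap T'|\lesssim\gamma(T')|T'|\log K$. By \eqref{E:lc}, the first sum in \eqref{E:bn} is thus acceptable for \eqref{E:weighted}.

\emph{Step 3: The broad terms.} Fix $\varpi,\varpi_1,\varpi_2$. From now on we consider only tiles $\omega$ in the $L$-grid of $\varpi$; let their sides be $L_1^{-1},L_2^{-1}$, so that $L_1L_2=K$. Partition $\R^3$ into lattice boxes of size $L_1\times L_2\times1$. Let $X_\rho$ be the part of $X$ in those boxes that contain at least $\rho K$ and fewer than $2\rho K$ cubes of $X$. A box meeting $T'$ lies in $10T'$. Therefore
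\begin{equation}\label{E:rich}
\text{if $T'$ meets $X_\rho$ in at least $\nu K$ unit time intervals, it is $(\nu,\rho)$-rich.}
\end{equation}
Tile $\R^3$ by translates of $D_\varpi[0,L^2/2)^3$, and let $Y$ be the intersection of $X_\rho$ with one of them. Let $\Xi$ be the sum of $\gamma(T')\mm(T')$ over the planks meeting $Y$. Each $T'$ occurs for $O(\log^2K)$ choices of $(\varpi,\varpi_1,\varpi_2,\rho,Y)$. It therefore suffices to normalize $\Xi=1$ and prove that
\begin{equation}\label{E:broad}
\int_Y\min_i|F_{\varpi_i}|^2\lesssim K^{O(\delta)}.
\end{equation}

A plank meeting $Y$ has $\gamma(T')\ge K^{-1}$, and hence $\mm(T')\le K$. By \eqref{E:lc}, the coefficients in \eqref{E:sample} obey $|c_w|\lesssim(1+|D_\omega^{-1}z-h/8|)^{O(1)}$ for all $z\in Y$. Thus, at each $z\in Y$, the terms with $z\notin Z_w(K^\delta)$ have absolute sum $O(K^{-100})$. Since $|Y|\le K^3$, such errors are negligible, and we omit them below.

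In particular, we keep only the $O(K^3)$ labels $w$ for which $Z_w(K^\delta)$ meets $Y$, and among these only those with $|c_w|\ge K^{-200}$. Let $\nu_wK$ be the number of unit time intervals in which $Z_w(2K^\delta)$ meets $Y$. By the definition of $X_\rho$,
\begin{equation}\label{E:shade}
|Y\cap Z_w(2K^\delta)|\lesssim K^{2+2\delta}\nu_w\rho.
\end{equation}
Sort the labels into $O(\log^2K)$ classes by the dyadic sizes of $|c_w|$ and $\nu_w$. At a logarithmic cost, we may replace $F_{\varpi_i}$ in \eqref{E:broad} by the sum $S_i$ over a single class $\cW_i$, on which $|c_w|\sim c_i$ and $\nu_w\sim\nu_i$. Put $m_i:=K^2c_i^2\#\cW_i$.

For every $t$ and every set of labels, Plancherel's theorem and the decay of $\psi$ give $\|\sum c_w\varphi_w(\cdot,t)\|_{L^2(\R^2)}^2\lesssim K\sum|c_w|^2$. In each unit time interval, apply this to the labels for which $Z_w(2K^\delta)$ meets $Y$ in that interval. We obtain
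\begin{equation}\label{E:second}
\int_Y|S_i|^2\lesssim\nu_im_i\qquad(i=1,2).
\end{equation}

Next, cover $Y$ by $O(1)$ families of disjoint translates of $D_\varpi B(0,L)$. Sort the translates by the dyadic numbers $M_1,M_2$ of sets $Z_w(K^\delta)$ from $\cW_1,\cW_2$ that meet them; if $M_1M_2=0$, the contribution is negligible. Let $Y'$ be the part of $Y$ covered by one class. A translate meeting $Z_w(K^\delta)$ lies in $Z_w(2K^\delta)$, so \eqref{E:shade} gives $M_i|Y'|\lesssim K^{2+2\delta}\nu_i\rho\,\#\cW_i$. By Cauchy--Schwarz and Theorem~\ref{T:DW},
\[
\int_{Y'}|S_1S_2|\lesssim K^\delta\prod_{i=1}^2\big(|Y'|M_iK^2c_i^4\#\cW_i\big)^{1/4}\lesssim K^{2\delta}\max_i\sqrt{\nu_i\rho}\,m_i.
\]
Sum over $Y'$, and use \eqref{E:second} for the index $i$ attaining this maximum. Then
\begin{equation}\label{E:both}
\int_Y\min\{|S_1|,|S_2|\}^2\lesssim K^{3\delta}\sum_{w\in\cW_i}\min\{\nu_w,\sqrt{\nu_w\rho}\}K^2|c_w|^2.
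\end{equation}

Finally, $Z_w(2K^\delta)$ meets $O(K^{3\delta})$ planks with tile $\omega$. One of them, $T'$, meets $Y$ in $\gtrsim K^{1-3\delta}\nu_w$ unit time intervals. By \eqref{E:rich} and \eqref{E:lc}, the term $w$ in \eqref{E:both} is $\lesssim K^{O(\delta)}\gamma(T')\mm(T')$. Each $T'$ is chosen for $O(K^{3\delta})$ labels, and \eqref{E:broad} follows.
\end{proof}

\section{Propagation: Proof of Proposition~\ref{P:mass}}\label{S:prop}

For an origin-symmetric convex body $E\subset\R^2$, let
\[
W(E):=|E|^{1-\kappa}(\diam E)^{2\kappa}\gtrsim|E|.
\]
On ellipses this is a constant multiple of the weight in \cite{OAI1}.

\begin{theorem}[{\cite[Theorem~2.2]{OAI1}}]\label{T:OAI}
Let $0<s\le1$. There is $\eps_0=\eps_0(\kappa,s)>0$ such that the following holds for each fixed $D\ge1$, as $M\to\infty$ through powers of $2$. Consider a random label determining vectors $U,V\in[-1,1]^2$, and a random time $t\in\{0,\frac1M,\dots,\frac{M-1}M\}$. Assume:
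\begin{enumerate}
\item Conditionally on the label, for each dyadic $1\le\Lambda\le M$, the time lies in one of at most $M^{\eps_0}\Lambda^s$ dyadic intervals of length $\Lambda^{-1}$, each of probability at most $M^{\eps_0}\Lambda^{-s}$.
\item $\Pr(U\in u+E,\ V\in x+E)\le B\,W(E)$ for all $u,x\in\R^2$ and all centered ellipses $E$ with semiaxes in $[M^{-D},1]$.
\end{enumerate}
Then the joint law of the label and the time dominates a measure of mass $M^{-o(1)}$ under which
\[
\{t=t_0,\ U\in u+E,\ V+t_0U\in x+M^{-1}E\}
\]
has measure at most $M^{-1-2s+11\kappa}B\,W(E)$, for all $t_0,u,x$ and all centered ellipses $E$ with semiaxes in $[M^{1-D},1]$.
\end{theorem}

This is the inequality $q_*\ge1+2s-10\kappa$ of \cite{OAI1} with the definition of $q_*$ written out; compare \cite[Section~2.1]{Temur}. Because it holds along every sequence of laws, the $o(1)$ is uniform in the law. We may also use a single $\eps_0=\eps_0(\kappa)$ for all $s\in[\kappa,1]$, with $12\kappa$ in place of $11\kappa$. Indeed, cover $[\kappa,1]$ by finitely many intervals with centers $s$ and radii $\frac12\min\{\kappa,\eps_0(\kappa,s)\}$, and take the least radius.

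We now fix integers $d\ge3/\eps_0$ and $k_0\ge d^3/\kappa$, put $\ell:=d^{k_0}$, and let $n\ge\ell/\kappa$ be a multiple of $\ell$. These choices are made for the following lemma.

\begin{lemma}\label{L:blocks}
Suppose that $0\le\hh(i,j)\le j-i$ and $\hh(i,j)+\hh(j,k)\le\hh(i,k)$ for all integers $0\le i\le j\le k\le n$. Then $[0,n]$ can be divided into blocks $[i,j]$ of a common length, a multiple of $d$ not exceeding $\ell$, such that all but a proportion $\kappa$ of them are \emph{regular}. This means that, with the \emph{slope} $s:=\hh(i,j)/(j-i)$,
\begin{equation}\label{E:regular}
|\hh(l,j)-s(j-l)|\le\frac{j-i}d\qquad\text{for }l\in[i,j]\cap\Big(i+\frac{j-i}d\Z\Big).
\end{equation}
\end{lemma}

\begin{proof}
Let $g_k:[0,n]\to[0,1]$ equal $1-\hh(i,j)/d^k$ on each $d$-adic block $[i,j]$ of length $d^k$. On a block of length $d^{k+1}$, the constant $g_{k+1}$ is at most the average of $g_k$. Hence $\int(g_k-g_{k+1})^2\le\int g_k^2-\int g_{k+1}^2$, and this is at most $n/k_0$ for some $k<k_0$. It follows that $|g_k-g_{k+1}|\le1/d$ throughout all but a proportion $d^3/k_0$ of the blocks of length $d^{k+1}$. On such a block, superadditivity gives $\hh(l,j)\ge(s-\frac1d)(j-l)$ and $\hh(i,l)\ge(s-\frac1d)(l-i)$. Since $\hh(i,l)+\hh(l,j)\le s(j-i)$, we get \eqref{E:regular}.
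\end{proof}

\subsection{A random chain of planks}
To prove Proposition~\ref{P:mass}, it suffices to consider a sequence of configurations with $K\to\infty$ and $\mm(\cX)>0$, and to prove the inequality along a subsequence. Starting from $\cX_0:=\cX$, Proposition~\ref{P:step} provides homogeneous families $\cX_1,\dots,\cX_n$ such that the members of $\cX_{j+1}$ are $(\nu_j,\rho_j)$-rich for $\cX_j$, and
\begin{equation}\label{E:iterate}
\mm(\cX)\le K^{o(1)}\,\mm(\cX_n)\prod_{j<n}\gamma_j,\qquad\gamma_j:=\min\{\nu_j,\sqrt{\nu_j\rho_j}\}.
\end{equation}
All these planks lie in $\{|x|\lesssim R^{10},|t|\le r_n\}$, and their sections contain $B(0,R^{-10})$. If a tube contains one of them, we may replace its axis by that of the plank, and its section $E$ by $2E\cap B(0,CR^{10})$, without losing any of these planks. So we need only test tubes whose sections lie between the discs of radii $R^{-10}$ and $CR^{10}$.

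For each $T'\in\cX_{j+1}$, designate exactly $\nu_jK$ time intervals and exactly $\rho_jK$ children from $\cX_j$ in each. Define a Markov chain $(T_n,\dots,T_0)$, with law $\PP$, as follows. Choose $T_n\in\cX_n$ with probability proportional to its mass. Given $T_{j+1}$, choose $T_j$ uniformly among its designated children. Write $\theta_j:=\theta(T_j)$ and $\ti_j:=\ti(T_j)$.

For $i<j$ we have $T_i\subseteq CT_j$. By homogeneity, $T_j$ determines all the tiles $\theta_l$ with $l<j$, so $T_i$ and $T_j$ determine the intermediate planks up to $O(1)$ choices. Thus
\begin{equation}\label{E:atom}
\PP(T_i\mid T_j)\lesssim\prod_{i\le l<j}(\nu_l\rho_lK^2)^{-1}.
\end{equation}

Along any path, the numbers $\PP(\ti_i\mid T_j)$ lie in $[K^{-2n},1]$. By dyadic pigeonholing and passage to a subsequence, there are an event $G$ with $\PP(G)=K^{-o(1)}$ and numbers $\hh(i,j)\ge0$, independent of $K$, such that
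\begin{equation}\label{E:h}
\PP(\ti_i\mid T_j)=K^{-\hh(i,j)+o(1)}\quad\text{uniformly on $G$, for all }i\le j.
\end{equation}
Given $T_j$, there are at most $K^{j-i}$ values of $\ti_i$, so $\hh(i,j)\le j-i$. Let $i\le j\le k$. Given $T_k$, at most $K^{\hh(i,k)+o(1)}$ values of $\ti_i$ occur on $G$. Since $\ti_i$ determines $\ti_j$, the Markov property shows that each of them has $\PP(G,\ti_i\mid T_k)\le K^{-\hh(i,j)-\hh(j,k)+o(1)}$. As $\PP(G)=K^{-o(1)}$, we conclude that $\hh(i,j)+\hh(j,k)\le\hh(i,k)$.

Fix the blocks given by Lemma~\ref{L:blocks}. For a block $[i,j]$ of slope $s$, put $M:=K^{j-i}\le\beta^{-1}$. Since $K^{\hh(l,l+1)}=\nu_lK^{1+o(1)}$, superadditivity yields
\begin{equation}\label{E:slope}
M^{1-s}\le K^{o(1)}\prod_{i\le l<j}\nu_l^{-1}.
\end{equation}

\subsection{Crossing one block}
Call a measure $\mu\le\one_G\PP$ on paths \emph{$(j,\Delta)$-spread} if its total mass $|\mu|$ is $K^{-o(1)}$ and
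\[
\mu(T_j\subseteq P)\le\Delta\,r_jW(E)\quad\text{for every $j$-tube $P$ with section $E$.}
\]

\begin{lemma}\label{L:cross}
Let $[i,j]$ be a block, and let $\mu$ be $(j,\Delta)$-spread.
\begin{enumerate}
\item The measure $\mu$ is $(i,CM^3\Delta)$-spread.
\item If the block is regular with slope $s\ge\kappa$, then some $\mu''\le\mu$ is $(i,\Delta'')$-spread, where $\Delta''=M^{15\kappa}\Delta\prod_{i\le l<j}(\nu_l^2\rho_l)^{-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $P$ be an $i$-tube with section $E$. If $T_i\subseteq P$, then \eqref{E:contain}, Lemma~\ref{L:geom}(1), and $T_i\subseteq CT_j$ give
\begin{equation}\label{E:parent}
\Pi_{\theta_j}\subseteq CME,\qquad U_{\theta_j}-x_P'\in Cr_i^{-1}E,\qquad x_{T_j}(t)-x_P(t)\in E+C\Pi_{\theta_j}\quad(t\in\ti_i).
\end{equation}
Thus $T_j$ lies in a fixed $j$-tube with axis $x_P$ and section $CME$, which proves (1). We prove (2) in two steps.

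\emph{Step 1: Application of Theorem~\ref{T:OAI}.} Discard the planks $T_j$ with $\mu(T_j)<\frac12|\mu|\PP(T_j)$; at least half of the mass remains. By \eqref{E:h}, conditionally on a remaining $T_j$, the interval $\ti_l$ takes at most $K^{\hh(l,j)+o(1)}$ values under $\mu$, each with probability at most $K^{-\hh(l,j)+o(1)}$. Let $t\in[0,1)$ be the relative position in $\ti_j$ of the left endpoint of $\ti_i$. Every dyadic scale lies between two of the scales in \eqref{E:regular}, and these have ratio $M^{1/d}$. So, conditionally on $T_j$, the time $t$ satisfies hypothesis (1) of Theorem~\ref{T:OAI}, with error $M^{2/d+o(1)}\le M^{\eps_0}$.

Fix a value of $\ti_j$, with left endpoint $t_*$. Given $T_j$, choose $y,y'$ uniformly in $\Pi_{\theta_j}$, independently of each other and of the rest of the path. Our label is $(T_j,y,y')$, and
\[
U:=r_jU_{\theta_j}+y,\qquad V:=x_{T_j}(t_*)+y'.
\]
Consider the event $\{U\in u+E,\ V\in x+E\}$, where $E$ is an ellipse with semiaxes at least $R^{-O(1)}$. Sort the planks $T_j$ by the least dyadic $\lambda\ge1$ with $\Pi_{\theta_j}\subseteq\lambda E$; there are $O(\log K)$ values. A translate of $E$ covers a proportion $O(\lambda^{-1})$ of $\Pi_{\theta_j}$, so the event has probability $O(\lambda^{-2})$ given $T_j$. The planks for which this probability is positive lie in one $j$-tube with section $5\lambda E$. The event therefore has measure $\lesssim\Delta r_jW(E)\log K$.

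Thus Theorem~\ref{T:OAI} applies to the normalized restriction of $\mu$ to this value of $\ti_j$, after we divide $U$ and $V$ by a fixed power of $R$ and take $D$ large in terms of $n$. We then undo both normalizations, using that $W$ is homogeneous, and average over $y,y'$. Doing this for every $\ti_j$, we obtain a measure $\mu'\le\mu$ of mass $K^{-o(1)}$ with the following property: for every $i$-tube $P'$ with section $E'$,
\begin{equation}\label{E:output}
\mu'\big(T_j\cap(\R^2\times\ti_i)\subseteq P'\big)\le K^{o(1)}M^{2-2s+12\kappa}\Delta\,r_iW(E').
\end{equation}
Indeed, for all $y,y'$, the event on the left fixes $t$, confines $U$ to a translate of $CME'$, and confines $V+tU$ to a translate of $CE'$. By John's theorem we may replace $E'$ by an ellipse, and $r_jW(CME')\sim M^3r_iW(E')$.

\emph{Step 2: Passage to the smaller planks.} Obtain $\mu''$ from $\mu'$ by discarding the pairs $(T_j,\ti_i)$ with $\mu'(T_j,\ti_i)<\frac12|\mu'|\PP(T_j,\ti_i)$. Again at least half of the mass remains. By \eqref{E:atom} and \eqref{E:h}, whenever the left side is nonzero,
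\begin{equation}\label{E:single}
\mu''(T_j,T_i)\le\PP(T_j,\ti_i)\frac{\PP(T_i\mid T_j)}{\PP(\ti_i\mid T_j)}\le K^{o(1)}\mu'(T_j,\ti_i)\,M^{s-2}\prod_{i\le l<j}(\nu_l\rho_l)^{-1}.
\end{equation}

Fix an $i$-tube $P$ with section $E$, and consider the paths with $T_i\subseteq P$. Take the tile $\theta_j$ of one such path and put $E':=E+\Pi_{\theta_j}$. We have $\beta r_j/r_i\le1$. Hence, by \eqref{E:parent} and Lemma~\ref{L:geom}(2), the set $E+\Pi_{\theta_j}$ is comparable to $E'$ for \emph{every} such path. By \eqref{E:parent} again, all these paths belong to the event in \eqref{E:output} for a single tube $P'$, with axis $x_P$ and section $CE'$.

For a given $T_j$, the possible planks $T_i\subseteq P$ share a tile. Their sections at a fixed time are disjoint, have area $\sim r_i$, and lie in a translate of $C(E\cap\Pi_{\theta_j})$. Symmetric convex bodies satisfy $|E\cap\Pi|\,|E+\Pi|\lesssim|E|\,|\Pi|$, as one sees by replacing them with ellipses and diagonalizing simultaneously. So the number of these planks is $O(M|E|/|E'|)$. Moreover, $E\subseteq E'\subseteq CME$ gives $W(E')/|E'|\lesssim M^{2\kappa}W(E)/|E|$. Summing \eqref{E:single} and applying \eqref{E:output}, we find that
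\[
\mu''(T_i\subseteq P)\le K^{o(1)}M^{1-s+14\kappa}\Delta\,r_iW(E)\prod_{i\le l<j}(\nu_l\rho_l)^{-1}.
\]
Now use \eqref{E:slope}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:mass}]
Let $P$ be an $n$-tube with section $E$. If an $n$-plank with tile $\theta$ lies in $P$, then $U(\theta)\subseteq x_P'+Cr_n^{-1}E$, by \eqref{E:contain} and Lemma~\ref{L:geom}(1). On $\Omega$ the map $U$ is injective, with Jacobian $\sim1$. These tiles therefore have total area $O(r_n^{-2}|E|)$. By \eqref{E:planch}, the measure $\one_G\PP$ is $(n,\Delta_n)$-spread, where
\[
\Delta_n:=\frac{C\|f\|_\infty^2}{r_n^2\,\mm(\cX_n)}.
\]

Apply Lemma~\ref{L:cross} to the blocks in decreasing order. Note that $\gamma_l^3\le\min\{\nu_l^3,\nu_l^2\rho_l\}\le1$. A regular block multiplies $\Delta$ by at most $M^{15\kappa}\prod_{i\le l<j}\gamma_l^{-3}$. This follows from part (2) if $s\ge\kappa$, and from part (1) and \eqref{E:slope} if $s<\kappa$. The other blocks together contribute $O(R^{3\kappa})$. We end with a measure that is $(0,R^{C\kappa}\Delta_n\prod_l\gamma_l^{-3})$-spread. A section $E$ with $|E|\gtrsim1$ and $\diam E\lesssim R^{10}$ has $W(E)\lesssim R^{20\kappa}|E|$. Since $T_0$ always lies in a member of $\mathcal P$, it follows that
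\[
\prod_l\gamma_l^3\le R^{C\kappa}\Delta_n\sum_{P\in\mathcal P}|P|.
\]
Insert this into the cube of \eqref{E:iterate}, and use $\mm(\cX_n)\lesssim r_n\|f\|_2^2$, which follows from \eqref{E:planch}.
\end{proof}

\section{The conic scales: Proof of Theorem~\ref{T:cubic}}\label{S:cone}

Let $\mathcal B$ be the ball of radius $\frac1{10}$ about $\Sigma(1,0)=(1,\frac12,0)$. For integers $k$ and $m\ge1$, put
\[
O_{k,m}:=\{(x,t):|x_1+2kx_2+4k^2t|\le m^2,\ |x_2+4kt|\le m,\ |t|\le1\}.
\]
The map $y\mapsto(y_1,y_2/R,y_3/R^2)$ takes the sets $N_{2k}\mathcal B$, $|k|\le R$, to separated sectors of aperture $\sim R^{-1}$ in the $O(R^{-2})$-neighborhood of the cone $y_1y_3=y_2^2$. The dual map takes $O_{k,m}$ to the wave envelope of a sector of aperture $\sim m/R$. So \cite[Theorem~1.3]{GWZ}, at scale $R^2$, has the following consequence.

\begin{theorem}[\cite{GWZ}]\label{T:GWZ}
Suppose that $G_k\in L^2(\R^3)$ has spectrum in $N_{2k}\mathcal B$, for $|k|\le R$. Then, for every $\eps>0$,
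\[
\Big\|\sum_kG_k\Big\|_4^4\lesssim R^\eps\Big(\sup_{k,m,z}\frac1{|O_{k,m}|}\int_{z+O_{k,m}}\sum_{|k'-k|\le m}|G_{k'}|^2\Big)\sum_k\|G_k\|_2^2.
\]
\end{theorem}

We combine it with Proposition~\ref{P:mass} through a greedy decomposition, similar to the decomposition by capacity in \cite{OAI2}.

\begin{proposition}\label{P:restricted}
For large $K$, we have $\int_{B(0,R)}|F_\Omega|^3\lesssim R^{C\kappa}\|f\|_\infty\|f\|_2^2$.
\end{proposition}

\begin{proof}
Normalize $\|f\|_2=1$, so that $\|f\|_\infty\ge R^{-1}$. For a $0$-plank $T=A_\theta(h+[0,1)^3)$, let $G_T(z):=F_\theta(z)\psi(A_\theta^{-1}z-h)$. Then $F_\Omega=\sum_TG_T$. On $B(0,R)$, the planks not contained in $\{|x|\le R^{10},|t|\le r_n\}$ contribute $O(R^{-10})$, and we discard them. The others have total mass $O(r_n)$.

We say that a family $\cX$ has \emph{density at most $\Lambda$} if its members contained in any $0$-tube $P$ have total mass at most $\Lambda|P|$. We claim that such a family satisfies
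\begin{equation}\label{E:cone}
\Big\|\sum_{T\in\cX}G_T\Big\|_3^3\lesssim R^{C\kappa}\Lambda^{1/2}\mm(\cX).
\end{equation}
Let $G_k$ be the sum of the $G_T$ with $T\in\cX$ and $\theta(T)=\theta^k$. Since $N_{2k}^\tr A_{\theta^k}=A_{\theta^0}$ and $\|A_{\theta^0}^{-1}\|\lesssim\beta$, the spectrum of $G_k$ lies in $N_{2k}\mathcal B$. Also, $|G_k|^2\lesssim|F_{\theta^k}|^2\sum_Tw_T^2$, with the sum over the same planks. In particular, $\|\sum G_k\|_2^2=\sum\|G_k\|_2^2\lesssim\mm(\cX)$.

If $|k'-k|\le m$, then $A_{\theta^{k'}}[-1,1]^3\subseteq C\beta^{-2}O_{k,m}$. Hence a plank with tile $\theta^{k'}$ whose weight $w_T$ exceeds $2^{-4l}$ somewhere on $z+O_{k,m}$ lies in $z+C2^l\beta^{-2}O_{k,m}$. The planks in the latter set are distributed among $O(2^l)$ $0$-tubes of total volume $O(2^{3l}\beta^{-6}|O_{k,m}|)$. Summing over $l\ge0$, we see that the supremum in Theorem~\ref{T:GWZ} is $O(\beta^{-6}\Lambda)$. Now \eqref{E:cone} follows from $\|\cdot\|_3^3\le\|\cdot\|_2\|\cdot\|_4^2$.

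The full family has density at most $R^2$. Let $\Lambda$ decrease through the dyadic numbers from $R^2$ to $R^{-10}$. At stage $\Lambda$, as long as some $0$-tube $P$ contains remaining planks of total mass greater than $\frac12\Lambda|P|$, remove these planks. Let $\cX_\Lambda$ be the family removed at this stage. It has density at most $\Lambda$, and the tubes used have total volume at most $2\mm(\cX_\Lambda)/\Lambda$. Proposition~\ref{P:mass} therefore gives
\[
\Lambda\,\mm(\cX_\Lambda)^2\lesssim R^{C\kappa}\|f\|_\infty^2.
\]
The family left at the end has density at most $R^{-10}$ and mass $O(r_n)$, so it obeys the same inequality. Apply \eqref{E:cone} to each of these $O(\log R)$ families.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:cubic}]
Call the radius in the theorem $R_0$. We may assume that it is large, and we take the least $K$ with $R=K^n\ge R_0^3$. By modulation, rotation, and reflection, we may assume that the ball is centered at $0$, and that $\tau\ge0$ and $\xi_1\ge|\xi|/2$ on the support of $f$. There we have
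\[
R_0^{-1}\le a-b\le4,\qquad|b|\le R_0(a-b).
\]
This region is covered by $O(\beta^{-2}\log R_0)$ images of $\Omega$ under maps $(a,b)\mapsto(\gamma a+c,\gamma b+c)$, with $R_0^{-1}\lesssim\gamma\lesssim1$ and $|c|\le2\gamma$. The corresponding Lorentz transformations preserve $\sigma$ and Lebesgue measure, and they have norm $O(R_0)$. Thus Proposition~\ref{P:restricted} gives
\[
\int_{B(0,R_0)}|\cE f|^3\lesssim R_0^{C\kappa}\|f\|_\infty\|f\|_2^2.
\]
Normalize $\|f\|_3=1$, and apply this to each of the $O(\log R_0)$ dyadic level sets on which $R_0^{-10}\le|f|\le R_0^{10}$. The rest of $f$ has $L^1$ norm $O(R_0^{-9})$ and is estimated trivially. Since $\kappa$ is arbitrary, the proof is complete.
\end{proof}

\section{Removing the spatial loss}\label{S:eps}

For $\lambda>0$, put $\alpha:=\min\{1,\lambda\}$ and
\[
\Gamma^\lambda:=\{\eta\in\Gamma:|\eta_1-1|\le\alpha/4,\ |\eta_2|\le\lambda/4\}.
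\]
This is a cap when $\lambda\le1$, and a strip made of about $\lambda$ unit sectors when $\lambda\ge1$.

\begin{proposition}\label{P:global}
Let $q>3$ and $\eps>0$. If $f$ is supported in $\Gamma^\lambda$, then
\[
\|\cE f\|_q\lesssim\begin{cases}\lambda^{\frac43-\frac4q}\|f\|_3,&\lambda\le1,\\ \lambda^{1-\frac3q+\eps}\|f\|_3,&\lambda\ge1.\end{cases}
\]
\end{proposition}

\begin{proof}
Substitute $\eta_1=1+\alpha\zeta_1$ and $\eta_2=\lambda\zeta_2$. An affine map of determinant $\alpha\lambda^3$ identifies $\Gamma^\lambda$ with the graph over $[-\frac14,\frac14]^2$ of
\[
\phi_\lambda(\zeta):=\frac{\zeta_2^2-(\alpha/\lambda)^2\zeta_1^2}{1+\alpha\zeta_1},
\]
and $\dd\sigma\sim\alpha\lambda\,\dd\zeta$. Let $E_\lambda$ be the extension operator of this graph over $[-\frac12,\frac12]^2$, with measure $\dd\zeta$. Put $A:=\max\{1,\lambda\}^{1/3+\eps}$. By rescaling, our goal is $\|E_\lambda g\|_q\lesssim A\|g\|_3$ for $g$ supported in $[-\frac14,\frac14]^2$.

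For every $\delta>0$, every ball $B_\varrho$ with $\varrho\ge1$, and every $g\in L^3([-\frac12,\frac12]^2)$, we have
\begin{equation}\label{E:local}
\|E_\lambda g\|_{L^3(B_\varrho)}\lesssim A\varrho^\delta\|g\|_3,
\end{equation}
uniformly in $\lambda$. When $\lambda\ge\varrho^{-1}$, this is Theorem~\ref{T:cubic}, rescaled. When $\lambda<\varrho^{-1}$, center the ball at $0$, note that $|\phi_\lambda-\phi_{1/\varrho}|\lesssim\varrho^{-1}$, and expand $e^{2\pi it(\phi_\lambda-\phi_{1/\varrho})}$ in a power series.

We now run Tao's argument \cite{Tao}, checking that it is uniform in $\lambda$. Call $J$ balls $B(z_i,\varrho)$ \emph{sparse} if their centers are $(J\varrho)^{10}$-separated. Choose a Schwartz function $\Psi$ with $|\Psi|\ge1$ on $B(0,1)$ and spectrum in $B(0,\frac1{10})$. Choose a smooth $\chi$, equal to $1$ on $[-\frac14,\frac14]^2$ and supported in $[-\frac13,\frac13]^2$. Put $\mathcal T_ig:=\Psi((\cdot-z_i)/\varrho)E_\lambda(\chi g)$.

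By Plancherel's theorem, $\|\mathcal T_i\|_{2\to2}^2\lesssim\varrho$. Since $\partial_2^2\phi_\lambda\sim1$, we have $|E_\lambda(\chi^2)(z)|\lesssim|z|^{-1/2}$ uniformly in $\lambda$. So, for $i\ne j$, the Hilbert--Schmidt norm of $\mathcal T_i\mathcal T_j^*$ is $O(\varrho^3(J\varrho)^{-5})=O(J^{-1})$. It follows that $\sum_i\|\mathcal T_ig\|_2^2\lesssim\varrho\|g\|_2^2$. Interpolating with $\|\widehat{\mathcal T_ig}\|_\infty\lesssim\varrho\|g\|_\infty$ gives
\[
\sum_i\|\widehat{\mathcal T_ig}\|_3^3\lesssim\varrho^2\|g\|_3^3.
\]
The spectrum of $\mathcal T_ig$ is foliated by vertical translates of the graph through distances $O(\varrho^{-1})$. Thus \eqref{E:local} and H\"older's inequality give $\|\mathcal T_ig\|_{L^3(B(z_i,\varrho))}\lesssim A\varrho^{\delta-2/3}\|\widehat{\mathcal T_ig}\|_3$. Consequently, for $g$ supported in $[-\frac14,\frac14]^2$, the bound \eqref{E:local} holds with $B_\varrho$ replaced by the union of any sparse family.

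By the covering lemma of \cite{Tao}, for every $k$, any $J$ unit cubes can be covered by $O_k(J^{1/k})$ sparse families of balls of radius $O_k(J^{C_k})$. Normalize $A\|g\|_3=1$. If $J$ unit lattice cubes $Q$ satisfy $\|E_\lambda g\|_{L^3(Q)}>y$, then $y^3J\lesssim J^{1/k+3\delta C_k}$. Taking $k$ large and then $\delta$ small, we get $J\lesssim y^{-q_0}$ for some $q_0<q$, and $y\lesssim1$ if $J\ge1$. Since $E_\lambda g$ has bounded spectrum, $\|E_\lambda g\|_q^q\lesssim\sum_Q\|E_\lambda g\|_{L^3(Q)}^q\lesssim1$.
\end{proof}

\section{The scaling line at low frequencies}\label{S:low}

\begin{proposition}\label{P:low}
If $3<q<4$ and $p=(q/2)'$, then $\cR_0^*(p\to q)$ holds.
\end{proposition}

A deduction of this type is sketched in \cite[Remark~5.2]{BOS}. We give a full proof, which is a shorter variant of Stovall's argument \cite{Stovall}.

The Lorentz group acts transitively on $\Gamma$, so it suffices to treat a neighborhood of one point. In \cite[Section~4]{BOS}, such a neighborhood is parametrized by a small square $Q$ so that the coordinate lines go to rulings and $\dd\sigma\sim\dd\zeta$. In this section, a \emph{tile} is a dyadic rectangle in $Q$ whose sides are at most a quarter of those of $Q$. Two tiles are \emph{related} if they have the same dimensions and, in each variable, their sides are nonadjacent but have adjacent parents. For a related pair $\pi=(\theta,\theta')$, put $B_\pi:=\cE f_\theta\,\cE f_{\theta'}$, where $f_\theta:=f\one_\theta$. We use the following facts.
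\begin{enumerate}
\item[(a)] $(\cE f)^2=\sum_\pi B_\pi$. Moreover, $\|\sum B_\pi\|_{q/2}^{q/2}\lesssim\sum\|B_\pi\|_{q/2}^{q/2}$ for any family of pairs of fixed dimensions (\cite[Lemma~4.6]{BOS} and \cite[Lemma~6.1]{TVV}).
\item[(b)] $\|B_\pi\|_{q_1/2}\lesssim|\theta|^{1-4/q_1}\|f_\theta\|_2\|f_{\theta'}\|_2$ for $q_1>\frac{10}3$ (\cite[Theorem~4.4]{BOS}).
\item[(c)] A Lorentz transformation maps any tile $\theta$ into a cap of radius $O(|\theta|^{1/2})$ about a fixed point (\cite[(5.1)]{BOS}).
\end{enumerate}
By (c) and Proposition~\ref{P:global},
\begin{equation}\label{E:tile}
\|\cE f_\theta\|_{q_0}\lesssim|\theta|^{\frac23-\frac2{q_0}}\|f_\theta\|_3\qquad(q_0>3).
\end{equation}
Fix $q_1$ with $\max\{q,\frac{10}3\}<q_1<4$, and interpolate (b) with the bound for $B_\pi$ that follows from \eqref{E:tile}. If $q_0$ is close enough to $3$, we obtain an exponent $s<p$ such that
\begin{equation}\label{E:bilinear}
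\|B_\pi\|_{q/2}\lesssim|\theta|^{\frac2p-\frac2s}\|f_\theta\|_s\|f_{\theta'}\|_s.
\end{equation}

\begin{lemma}\label{L:shapes}
There is $c>0$ with the following property. If $|f|\le1$ and the sides of the tiles $\theta,\tilde\theta$ in some variable differ by a factor of at least $\Lambda\ge1$, then
\[
\|\cE f_\theta\,\cE f_{\tilde\theta}\|_{q/2}\lesssim\Lambda^{-c}(|\theta||\tilde\theta|)^{1/p}.
\]
\end{lemma}

\begin{proof}
By \eqref{E:tile} and H\"older's inequality, it suffices to prove this with $q=4$ and $p=2$. Write $\theta=I\times J$ and $\tilde\theta=\tilde I\times\tilde J$, where by symmetry $|\tilde I|\le|I|/\Lambda$. The part of $\theta$ where $\zeta_1$ is within $\Lambda^{-1/2}|I|$ of $\tilde I$ has area $O(\Lambda^{-1/2}|\theta|)$. By the Stein--Tomas inequality, it contributes $O(\Lambda^{-1/4}(|\theta||\tilde\theta|)^{1/2})$.

For the rest, fix $\tilde\zeta_1\in\tilde I$ and consider the map sending $(\zeta,\tilde\zeta_2)$ to the sum of the points of $\Gamma$ with parameters $\zeta$ and $\tilde\zeta$. Its Jacobian is $\sim|\zeta_1-\tilde\zeta_1|\ge\Lambda^{-1/2}|I|$. To see this, move the neighborhood close to $(a,b)=(1,-1)$, where $a$ and $b$ are smooth reparametrizations of the two coordinates. The vector $(U(a,b),1)$ is normal to the surface at $\Sigma(a,b)$, and
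\[
(U(a,b),1)\cdot\partial_{\tilde b}\Sigma(\tilde a,\tilde b)=\frac{(\tilde a-a)(\tilde a-b)}{(\tilde a-\tilde b)^2}.
\]
The map is at most two-to-one, since a line not contained in a quadric meets it at most twice. Apply Plancherel's theorem, and then Minkowski's inequality in $\tilde\zeta_1$. This gives the bound
\[
C|\tilde I|\big(\Lambda^{1/2}|I|^{-1}|\theta||\tilde J|\big)^{1/2}\lesssim\Lambda^{-1/4}(|\theta||\tilde\theta|)^{1/2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:low}]
Since $p<q$, Marcinkiewicz interpolation along the scaling line reduces us to proving $\|\cE f\|_q\lesssim|X|^{1/p}$ when $|f|\le\one_X$. Put
\[
b_\theta:=|\theta|^{\frac1p-\frac1s}|X\cap\theta|^{\frac1s}|X|^{-\frac1p}\le1,
\]
and fix $p<r<q$. We claim that $\sum_\theta b_\theta^r\lesssim1$, the sum being over all tiles. Let $1<p_*<r_*$, and let $g\ge0$ be a function on $\R$ with $\|g\|_{p_*}=1$. Its average over a dyadic interval $I\ni x$ is at most $\min\{\mathcal Mg(x),|I|^{-1/p_*}\}$, where $\mathcal M$ is the Hardy--Littlewood maximal operator. Summing two geometric series, we get
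\[
\sum_I\Big(|I|^{\frac1{p_*}-1}\int_Ig\Big)^{r_*}\lesssim\int\sum_{I\ni x}|I|^{\frac{r_*}{p_*}-1}\min\{\mathcal Mg(x),|I|^{-\frac1{p_*}}\}^{r_*}\dd x\lesssim\int(\mathcal Mg)^{p_*}\lesssim1.
\]
By Minkowski's inequality, this $L^{p_*}\to\ell^{r_*}$ bound can be applied in each of two variables. Taking $p_*=p/s$, $r_*=r/s$, and $g=\one_X$ proves the claim.

For dyadic $\delta\le1$, consider the related pairs with $\delta/2<\max\{b_\theta,b_{\theta'}\}\le\delta$. There are $O(\delta^{-r})$ of them. Each satisfies $|\theta|\lesssim\delta^{-C}|X|$ and, by \eqref{E:bilinear}, $\|B_\pi\|_{q/2}\lesssim\delta^2|X|^{2/p}$. Given a large constant $A$, split these pairs into $O(A^2\log^2(2/\delta))$ classes so that, within a class, unequal side lengths in the same variable differ by a factor of at least $\delta^{-A}$. If $\pi,\tilde\pi$ lie in one class and have different dimensions, then H\"older's inequality, Lemma~\ref{L:shapes}, and \eqref{E:tile} give
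\[
\int|B_\pi B_{\tilde\pi}|^{q/4}\lesssim\delta^{cAq/4-C}|X|^{q/p}.
\]
Fix a class, and let $B^{\mathbf d}$ be the sum of its $B_\pi$ with dimensions $\mathbf d$. We expand $|\sum_{\mathbf d}B^{\mathbf d}|^2$ and use $q/4<1$ together with (a). For $A$ large, this yields
\[
\Big\|\sum_{\mathbf d}B^{\mathbf d}\Big\|_{q/2}^{q/2}\lesssim\sum_{\mathbf d}\|B^{\mathbf d}\|_{q/2}^{q/2}+\delta^{-2r+cAq/4-C}|X|^{q/p}\lesssim\delta^{q-r}|X|^{q/p}.
\]
Since $r<q$, we can sum over the classes and over $\delta$, and obtain $\|\cE f\|_q^2\lesssim|X|^{2/p}$.
\end{proof}

\section{Bounds on annuli and the proof of Theorem~\ref{T:main}}\label{S:global}

By symmetry we work in $\{\tau\ge0\}$. Let $\Gamma_N$ be the part of this half of $\Gamma$ where $|\xi|\sim2^N$. For $C\le k<N$, an \emph{$(N,k)$-sector} is the subset of $\Gamma_N$ where $|\xi/|\xi|-\omega|<2^{-k}$, for some $\omega\in\mathbb S^1$. Two such sectors are \emph{related} if $2^{-k+4}\le|\omega-\omega'|\le2^{-k+8}$. Consider the inequality
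\begin{equation}\label{E:sectors}
\|\cE f_1\,\cE f_2\|_{q/2}\lesssim2^{-(N-k)\alpha}\|f_1\|_s\|f_2\|_s,
\end{equation}
for all $f_1,f_2$ supported in related $(N,k)$-sectors. We use three results from \cite{BOS}.
\begin{enumerate}
\item[(A)] If $q>\frac{10}3$, then \eqref{E:sectors} holds with $s=2$ and $\alpha=\frac6q-1$ (\cite[Theorem~6.3]{BOS}; see also \cite{Candy}).
\item[(B)] Let $3<q<4$ and $s\le(q/2)'\le p\le q$. If $\cR_0^*(p\to q)$ holds and \eqref{E:sectors} holds with some $\alpha>\frac2s-\frac2q$, then $\cE$ is of restricted strong type $(p,q)$ on $\Gamma_N$, uniformly in $N$ (a special case of \cite[Lemma~6.4]{BOS}).
\item[(C)] Let $3<q_0<4$. If $\cE:L^{(q_0/2)'}(\Gamma_N)\to L^{q_0}$ is bounded uniformly in $N$, then $\cR^*((q/2)'\to q)$ holds for $q_0<q<4$. If $\cE:L^{q_0}(\Gamma_N)\to L^{q_0}$ is bounded uniformly in $N$, then $\cR^*(q\to q)$ holds for $q_0<q<4$ (\cite[Lemmas~8.1 and~8.2]{BOS}).
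\end{enumerate}

\begin{lemma}\label{L:sectors}
For every $3<q<4$, the inequality \eqref{E:sectors} holds with some $s<(q/2)'$ and some $\alpha>\frac2s-\frac2q$.
\end{lemma}

\begin{proof}
After a rotation, an $(N,k)$-sector lies in $\{\eta_1\sim2^N,\ |\eta_2|\lesssim2^{N-k}\}$. It is therefore covered by $O(1)$ images of $\Gamma^\lambda$, with $\lambda\sim2^{N-k}$, under the boosts $\eta\mapsto(c\eta_1,\eta_2,\eta_3/c)$. By Proposition~\ref{P:global} and Cauchy--Schwarz, \eqref{E:sectors} holds with
\[
(q,s,\alpha)=\Big(q_0,\ 3,\ \frac6{q_0}-2-2\eps\Big)
\]
for all $q_0>3$ and $\eps>0$. Interpolate this with (A) at a fixed exponent $q_1$ satisfying $\max\{q,\frac{10}3\}<q_1<4$. The quantities
\[
\frac1s-1+\frac2q\qquad\text{and}\qquad\alpha-\frac2s+\frac2q
\]
are affine in the interpolation parameter. At the endpoint given by (A), they equal $\frac2{q_1}-\frac12>0$ and $\frac8{q_1}-2>0$. At the other endpoint, they tend to $0$ as $q_0\to3$ and $\eps\to0$. So both are positive at the exponent $q$, once $q_0-3$ and $\eps$ are small enough.
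\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
As noted in the introduction, only the range $3<q\le\frac{10}3$, $(q/2)'\le p\le q$ remains. By Proposition~\ref{P:low} and H\"older's inequality, $\cR_0^*(p\to q)$ holds whenever $3<q<4$ and $p\ge(q/2)'$. Lemma~\ref{L:sectors} and (B) then give uniform restricted strong type bounds on the $\Gamma_N$, along both of the segments $p=(q/2)'$ and $p=q$, $3<q<4$. Marcinkiewicz interpolation along each segment upgrades these to strong type bounds. By (C), both $\cR^*((q/2)'\to q)$ and $\cR^*(q\to q)$ hold for every $3<q<4$. The intermediate values of $p$ follow from the Riesz--Thorin theorem.
\end{proof}

\end{document}
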